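\documentclass{amsart}
\title{A Sharp Multiplicity Version of the Saxl Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\begin{abstract}
Write $\rho_n=(n,n-1,\ldots,1)$ for the staircase partition and $N=\binom{n+1}{2}$ for its size. The Saxl conjecture, recently proved by OpenAI, says that each irreducible representation $S^\lambda$ of $S_N$ occurs in $S^{\rho_n}\otimes S^{\rho_n}$. We show that it occurs at least $(e^2/8)^{N+o(N)}\dim S^\lambda$ times, uniformly in $\lambda$, and that the constant $e^2/8$ is best possible. The argument includes a new and short proof of the conjecture. For large $n$ we deduce which irreducibles occur in the symmetric square, in the exterior square, and in the corresponding products for the alternating group. We also prove a modular version at every odd prime for which $S^{\rho_n}$ is projective.
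\end{abstract}
\maketitle

\section{Introduction}
\noindent
We keep the notation of the abstract, put $f^\lambda=\dim S^\lambda$, and let $g_\lambda$ be the multiplicity of $S^\lambda$ in $S^{\rho_n}\otimes S^{\rho_n}$. Saxl conjectured in 2012 that $g_\lambda>0$ for all partitions $\lambda$ of $N$, prompted by the behaviour of Steinberg characters \cite{HSTZ}. Partial results came from character values \cite{PPV}, highest weight vectors \cite{Ike}, spin characters \cite{Bes} and decomposition numbers \cite{BBS}. Luo and Sellke \cite{LuS} found every irreducible in the fourth tensor power for large $n$, and Harman and Ryba \cite{HR} found every irreducible in the cube for all $n$. In September 2026 OpenAI proved the conjecture itself \cite{OAI1}, and also a version for non-triangular degrees \cite{OAI2}. Slonim's exposition \cite[Section 9.1]{Slo1} extracts from that proof a recursive lower bound on $g_\lambda$, which has size $e^{\Theta(N)}$ at $\lambda=\rho_n$. For this one partition the true value is known to be far larger, namely $g_{\rho_n}\sim e^{-1/24}(f^{\rho_n})^3/N!$ \cite{Slo2}. We obtain a bound on this scale for all $\lambda$ at once. Put $\theta=e^2/8=0.9236\ldots$

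\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following hold for all $n\geq1$.
\begin{enumerate}
\item $g_\lambda\geq 2^{1-N}f^\lambda$ for every partition $\lambda$ of $N$.
\item $g_\lambda\geq \theta^Ne^{-CN^{5/6}}f^\lambda$ for every partition $\lambda$ of $N$.
\item Some $\lambda$ has $g_\lambda\leq\theta^Ne^{C\sqrt N}f^\lambda$.
\end{enumerate}
Moreover, $g_\lambda=\theta^{N+o(N)}f^\lambda$ along any sequence of partitions with $\lambda_1+\lambda_1'=o(N)$.
\end{theorem}

Thus the number of copies of the square needed to contain the regular representation is $(8/e^2)^{N+o(N)}$. Up to the error term, this is the number forced by dimensions alone. Tensoring once more shows that for large $n$ the cube contains $e^{-O(N^{5/6})}(f^{\rho_n})^3/N!$ copies of the regular representation. The proof does not use \cite{OAI1}, so part (1) gives a new proof of the Saxl conjecture.

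The bound is strong enough to settle two finer questions for large $n$. Bessenrodt and Bowman asked how the constituents divide between the symmetric and exterior squares \cite[Conjecture 10.2]{BB}. Heide, Saxl, Tiep and Zalesski asked for an irreducible representation of the alternating group $A_N$ whose square contains all irreducibles \cite[Remark 1.3]{HSTZ}. Slonim proposed statement (3) below as a precise form of this for triangular degrees \cite[Conjecture 9.1]{Slo1}. Let $U^+$ and $U^-$ be the irreducible constituents of $S^{\rho_n}$ on $A_N$.

\begin{theorem}\label{thm:split}
The following hold for all sufficiently large $n$.
\begin{enumerate}
\item $\Sym^2S^{\rho_n}$ contains every $S^\lambda$, except that $\lambda=(1^N)$ is missing when $n\equiv2\pmod4$.
\item $\bigwedge^2S^{\rho_n}$ contains every $S^\lambda$, except that $\lambda=(N),(N-1,1),(N-2,2)$ are missing, as is $\lambda=(1^N)$ when $n\not\equiv2\pmod 4$.
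\item Each of $U^+\otimes U^+$, $U^+\otimes U^-$ and $U^-\otimes U^-$ contains every nontrivial irreducible representation of $A_N$. The two squares contain the trivial one exactly when $n\not\equiv2\pmod4$.
\end{enumerate}
\end{theorem}

Bessenrodt, Bowman and Sutton \cite{BBS} conjectured that in characteristic $2$ the square contains every projective indecomposable module. We do not prove this, but we do prove the same statement at all the other primes for which $\rho_n$ is a core.

\begin{theorem}\label{thm:modular}
Let $p\geq2n$ be an odd prime and let $D$ be a simple $\overline{\mathbb F}_pS_N$-module. The projective cover of $D$ is a summand of the reduction of $S^{\rho_n}\otimes S^{\rho_n}$ modulo $p$, with multiplicity at least $2^{1-N}\dim D$.
\end{theorem}

The main step is a recursion which divides a staircase into four staircases of half the height. Such a division was used with the semigroup property in \cite{LuS}. Here it comes from spin characters, which were applied to the conjecture in a different way in \cite{Bes}. As in the first proof of \cite{HR}, we expand an internal product into nonnegative terms and keep one of them.

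\section{Proof using Spin Representations}\label{sec:spin}
\noindent
We identify a real class function $F$ on $S_k$ with its Frobenius characteristic, and write $F(w)$ for its value at $w\in S_k$. Multiplication of symmetric functions is then induction, the coproduct $\Delta$ is restriction to Young subgroups, and the internal product $*$ is the pointwise product. The regular character is $p_1^k=\sum_\lambda f^\lambda s_\lambda$. Let $d(F)=F(1)/k!$ be the coefficient of $p_1^k$ in the power sum expansion of $F$, so that $d(FG)=d(F)d(G)$.

We write $F\geq G$ if $F-G$ is a nonnegative real combination of Schur functions. Inequalities between nonnegative elements can be multiplied. We write $\ell(\mu)$ for the number of parts of $\mu$, and $\cyc(w)$ for the number of cycles of $w$, counting fixed points. We need some classical facts about Schur's $P$-functions, which are indexed by strict partitions (those with distinct parts).

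\begin{lemma}[See \cite{Mac} Sections III.2, III.5 and III.8, and \cite{Ste}]\label{lem:P}
\
\begin{enumerate}
\item The $P_\mu$ form a basis of $\mathbb R[p_1,p_3,p_5,\ldots]$. We have $P_{\rho_n}=s_{\rho_n}$ and
\[
d(P_\mu)=2^{|\mu|-\ell(\mu)}\prod_i\frac1{\mu_i!}\prod_{i<j\leq\ell(\mu)}\frac{\mu_i-\mu_j}{\mu_i+\mu_j}>0.
\]
\item There are integers $b^\lambda_{\mu\nu}\geq0$, vanishing unless $\mu,\nu\subseteq\lambda$, with
\[
P_\mu P_\nu=\sum_\lambda b^\lambda_{\mu\nu}P_\lambda,\qquad
\Delta P_\lambda=\sum_{\mu,\nu}2^{\ell(\mu)+\ell(\nu)-\ell(\lambda)}\,b^\lambda_{\mu\nu}\,P_\mu\otimes P_\nu .
\]
We have $b^{\mu+\nu}_{\mu\nu}=1$, and $b^{\mu\cup\nu}_{\mu\nu}=1$ if $\mu$ and $\nu$ have no common part.
\item For each strict partition $\mu$ of $k$, the double cover $\widetilde S_k$ has a spin character $\zeta^\mu$ which is irreducible or the sum of two associate irreducibles, each of degree a power of $2$ times $k!\,d(P_\mu)$. There are constants $c_\mu>0$, and a lift $\widetilde w$ of each $w\in S_k$ not depending on $\mu$, such that
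\[
\zeta^\mu(\widetilde w)=c_\mu\,2^{-\cyc(w)/2}P_\mu(w).
\]
\end{enumerate}
\end{lemma}

\noindent
The two special values in (2) follow from unitriangularity in the dominance order: of the $P_\mu$ with respect to the monomial functions, and of the $Q_\mu=2^{\ell(\mu)}P_\mu$ with respect to the products $Q_{(\mu_1)}Q_{(\mu_2)}\cdots$.

\begin{definition}
For class functions $F,G$ on $S_k$, let $(F\circ G)(w)=2^{-\cyc(w)}F(w)G(w)$. Extend this bilinearly, with $F\circ G=0$ for functions of different degrees.
\end{definition}

\noindent
In the next lemma we abbreviate $\Delta F$ to $\sum F'\otimes F''$.

\begin{lemma}\label{lem:circ}
We have $P_\mu\circ P_\nu\geq0$ for all strict $\mu,\nu$. For all symmetric functions,
\begin{align}
F*G&=\sum(F'\circ G')(F''\circ G''),\label{eq:cut}\\
(F_1F_2)\circ(G_1G_2)&=\sum(F_1'\circ G_1')(F_1''\circ G_2')(F_2'\circ G_1'')(F_2''\circ G_2'').\label{eq:mackey}
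\end{align}
\end{lemma}

\begin{proof}
A product of two spin characters is a character of $S_k$, and $\zeta^\mu\zeta^\nu=c_\mu c_\nu\,P_\mu\circ P_\nu$ by Lemma \ref{lem:P} part (3). This gives the first claim.

The function $2^{\cyc}$ is the permutation character on all subsets of $\{1,\ldots,k\}$. Hence $F*G=2^{\cyc}\cdot(F\circ G)$ is obtained by restricting $F\circ G$ to $S_j\times S_{k-j}$, inducing back, and summing over $j$. Since $\cyc$ is additive on Young subgroups, this is \eqref{eq:cut}. The same additivity and the projection formula give $(F_1F_2)\circ G=\sum(F_1\circ G')(F_2\circ G'')$. Apply this with $G=G_1G_2$, and then once more to each of the two factors, to get \eqref{eq:mackey}.
\end{proof}

\begin{definition}
Let $\sigma_n=(n,n-2,n-4,\ldots)$, with $\sigma_0$ empty. Put $Y_n=P_{\sigma_n}$ and $Z_n=Y_n\circ Y_n$.
\end{definition}

\noindent
In particular $Z_0=1$ and $Z_1=p_1/2$. The partitions $\sigma_n$ are related to staircases in two ways:
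\[
\rho_n=\sigma_n\cup\sigma_{n-1},\qquad \sigma_n=\rho_a+\rho_b\quad\text{where } a=\lceil n/2\rceil,\ b=\lfloor n/2\rfloor .
\]
Both relations lift to symmetric functions. The second lift is known. To our knowledge it goes back to Worley \cite{Wor}, and \cite{NN} classifies the irreducible induced spin characters to which such identities lead. We include the short proof.

\begin{lemma}\label{lem:two}
Let $n\geq1$.
\begin{enumerate}
\item $\Delta s_{\rho_n}$ is a nonnegative combination of the $P_\mu\otimes P_\nu$ with $\mu,\nu\subseteq\rho_n$. The terms $Y_n\otimes Y_{n-1}$ and $Y_{n-1}\otimes Y_n$ each have coefficient $1$.
\item $Y_n=s_{\rho_a}s_{\rho_b}$, where $a=\lceil n/2\rceil$ and $b=\lfloor n/2\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from Lemma \ref{lem:P}. That lemma also shows that $s_{\rho_a}s_{\rho_b}-Y_n$ is a nonnegative combination of $P$-functions, so for (2) it is enough to check that $d(Y_n)=d(s_{\rho_a})d(s_{\rho_b})$. This is clear for $n=0,1$. For $n\geq2$ we have $\{2a-1,2b\}=\{n,n-1\}$, and so
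\[
\frac{d(Y_n)}{d(Y_{n-2})}=\frac{2^{n-1}}{n!}\prod_{j=1}^{a-1}\frac{j}{n-j}=\frac{2^{a-1}(a-1)!\cdot2^b\,b!}{(2a-1)!\,(2b)!}=\frac1{(2a-1)!!\,(2b-1)!!}.
\]
The hook length formula gives $d(s_{\rho_j})/d(s_{\rho_{j-1}})=1/(2j-1)!!$, and the claim follows by induction.
\end{proof}

\begin{theorem}\label{thm:rec}
For $n\geq1$ we have $s_{\rho_n}*s_{\rho_n}\geq2Z_nZ_{n-1}$. For $n\geq2$, with $a=\lceil n/2\rceil$ and $b=\lfloor n/2\rfloor$, we have
\[
Z_n\geq Z_aZ_{a-1}Z_bZ_{b-1}.
\]
\end{theorem}

\begin{proof}
Take $F=G=s_{\rho_n}$ in \eqref{eq:cut} and expand the coproducts in $P$-functions. Every term is nonnegative by Lemmas \ref{lem:circ} and \ref{lem:two}. Choosing $Y_n\otimes Y_{n-1}$ from both coproducts gives $Z_nZ_{n-1}$, and so does choosing $Y_{n-1}\otimes Y_n$ from both.

By Lemma \ref{lem:two} part (2), $Z_n$ is the left side of \eqref{eq:mackey} with $F_1=G_1=s_{\rho_a}$ and $F_2=G_2=s_{\rho_b}$. Again every term is nonnegative. Since $a$ is $b$ or $b+1$, we can write $\{b,b-1\}=\{a-1,c\}$. Choose $Y_a\otimes Y_{a-1}$ from the coproducts of $F_1$ and $G_1$, and $Y_{a-1}\otimes Y_c$ from those of $F_2$ and $G_2$. The resulting term is
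\[
(Y_a\circ Y_a)(Y_{a-1}\circ Y_{a-1})(Y_{a-1}\circ Y_{a-1})(Y_c\circ Y_c)=Z_aZ_{a-1}Z_bZ_{b-1}.\qedhere
\]
\end{proof}

\begin{example}
We have $Y_2=p_1^2$ and $Y_3=s_{21}s_1=(p_1^4-p_3p_1)/3$, so $Z_2=p_1^2/2$ and $Z_3=p_1^4/6+p_3p_1/12$. The recursion for $n=3$ reads
\[
Z_3-Z_2Z_1^2=\tfrac18\left(s_4+s_{31}+s_{211}+s_{1111}\right)\geq0 .
\]
\end{example}

\begin{corollary}\label{cor:Z}
$Z_n\geq(p_1/2)^{|\sigma_n|}$ for all $n\geq0$.
\end{corollary}

\begin{proof}
Equality holds for $n=0,1$. For $n\geq2$ the four indices in Theorem \ref{thm:rec} are smaller than $n$, and the four degrees add up to $|\sigma_n|$, so induction applies.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:main} part (1):}
Theorem \ref{thm:rec} and Corollary \ref{cor:Z} give $s_{\rho_n}*s_{\rho_n}\geq2(p_1/2)^N$. Now compare the coefficients of $s_\lambda$. \hfill$\square$

\section{Sharpening using Shifted Schur Functions}\label{sec:sharp}
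\noindent
Most of the loss above occurs in the last steps of the recursion, so we will stop it early. The remaining factors will be absorbed one at a time into a large power of $p_1$, which acts as a catalyst in the sense of quantum information theory. We write $f^{\lambda/\alpha}$ for the number of standard tableaux of shape $\lambda/\alpha$, and $c(u)$ for the content of a box $u$.

\begin{lemma}[Okounkov--Olshanski, Sections 3, 4, 8 and 11 of \cite{OO}]\label{lem:OO}
For partitions $\alpha$ and $\lambda$ put
\[
s^*_\alpha(\lambda)=\sum_T\prod_{u\in\alpha}\bigl(\lambda_{T(u)}-c(u)\bigr),
\]
where $T$ runs over the fillings of $\alpha$ by positive integers which decrease weakly along rows and strictly down columns. Then $s^*_\alpha(\lambda)=s^*_{\alpha'}(\lambda')\geq0$. If $|\alpha|=k\leq M=|\lambda|$, then
\[
\frac{f^{\lambda/\alpha}}{f^\lambda}=\frac{s^*_\alpha(\lambda)}{M(M-1)\cdots(M-k+1)}.
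\]
\end{lemma}

\noindent
The proof of the next proposition uses a one-sided form of the Vershik--Kerov approximation of characters by Thoma characters \cite{VK}.

\begin{proposition}\label{prop:absorb}
Let $F\geq0$ have degree $k\geq16$, and suppose that $F$ is a nonnegative combination of products of odd power sums. Then for all $m\geq k^3$,
\[
F\,p_1^m\geq e^{-4\sqrt k}\,d(F)\,p_1^{m+k}.
\]
\end{proposition}

\begin{proof}
Let $\lambda$ be a partition of $M=m+k$. Let $r$ be the number of its rows which are longer than $\sqrt M$, and put $\nu=(\lambda_{r+1},\lambda_{r+2},\ldots)$. Define nonnegative numbers
\[
x_i=\lambda_i-k\quad(i\leq r),\qquad y_j=\max(\nu'_j-k,0).
\]
Since $r\leq\sqrt M$ and $\nu$ has at most $\sqrt M$ columns, we have $\sum x_i+\sum y_j\geq M-2k\sqrt M$.

Let $|\alpha|=k$. In a filling $T$ from Lemma \ref{lem:OO}, the entries greater than $r$ occupy a partition $\beta\subseteq\alpha$. Summing over these entries gives $s_\beta^*(\nu)\geq0$. Each other box, with entry $i\leq r$, contributes a factor of at least $x_i$, because contents in $\alpha$ are less than $k$. Hence
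\[
s^*_\alpha(\lambda)\geq\sum_{\beta\subseteq\alpha}s^*_\beta(\nu)\,s_{\alpha/\beta}(x).
\]
Apply the same argument to $s^*_\beta(\nu)=s^*_{\beta'}(\nu')$, separating off the rows of $\nu'$ of length at least $k$ and keeping only the term of the empty partition. This gives $s^*_\beta(\nu)\geq s_{\beta'}(y)$. Therefore
\[
s^*_\alpha(\lambda)\geq\sum_{\beta\subseteq\alpha}s_{\alpha/\beta}(x)s_{\beta'}(y)=\psi(s_\alpha),
\]
where $\psi$ is the ring homomorphism with $\psi(p_t)=\sum x_i^t+(-1)^{t-1}\sum y_j^t$.

Write $F=\sum a_\alpha s_\alpha$ with $a_\alpha\geq0$. The coefficient of $s_\lambda$ in $Fp_1^m$ is
\[
\sum_\alpha a_\alpha f^{\lambda/\alpha}\geq f^\lambda M^{-k}\psi(F).
\]
As $\psi(p_t)\geq0$ for odd $t$, we have $\psi(F)\geq d(F)\psi(p_1)^k$. Finally $\psi(p_1)/M\geq1-2/\sqrt k\geq e^{-4/\sqrt k}$, because $M\geq k^3$ and $k\geq16$.
\end{proof}

\noindent
Each $Z_j$ of degree at least $16$ satisfies these hypotheses, since its values are nonnegative and vanish on elements of even order. It remains to find $d(Z_j)$. Put $N_j=\binom{j+1}2$ and $\kappa_j=(f^{\rho_j})^2/N_j!$.

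\begin{lemma}\label{lem:kappa}
For $j\geq1$ we have $\kappa_j=\theta^{N_j}e^{O(j)}$ and $d(Z_j)=\theta^{|\sigma_j|}e^{O(j)}$.
\end{lemma}

\begin{proof}
By the hook length formula, $\kappa_j/\kappa_{j-1}$ is $N_j!/N_{j-1}!$ divided by $((2j-1)!!)^2$. The numerator is $(j^2/2)^je^{O(1)}$, and Stirling's formula gives $(2j-1)!!=(2j/e)^je^{O(1)}$. So $\kappa_j/\kappa_{j-1}=\theta^je^{O(1)}$, which proves the first estimate.

Let $a=\lceil j/2\rceil$, $b=\lfloor j/2\rfloor$ and $m=|\sigma_j|=N_a+N_b$. By Lemma \ref{lem:two} part (2),
\[
d(Z_j)=2^{-m}\,m!\,d(Y_j)^2=2^{-m}\binom m{N_a}\kappa_a\kappa_b.
\]
Since $0\leq N_a-N_b\leq j$, the factor $2^{-m}\binom m{N_a}$ is $e^{O(j)}$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:main} part (2):}
Let $E(n)$ be the least nonnegative number such that $Z_n\geq e^{-E(n)}(\theta p_1)^{|\sigma_n|}$. It is finite by Corollary \ref{cor:Z}. Take $n$ large, put $a=\lceil n/2\rceil$, and let $K$ be the largest integer with $|\sigma_K|^3\leq|\sigma_a|$. Since $|\sigma_j|\sim j^2/4$, the number $K$ has order $n^{1/3}$.

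Start from $Z_n\geq Z_aZ_{a-1}Z_bZ_{b-1}$. Leave the first factor alone, and apply Theorem \ref{thm:rec} repeatedly to the others until all of their indices are at most $K$. An index greater than $K$ is replaced by indices at least $K/2-1$. We arrive at
\[
Z_n\geq Z_a\prod_iZ_{j_i}\geq e^{-E(a)}(\theta p_1)^{|\sigma_a|}\prod_iZ_{j_i},\qquad K/2-1\leq j_i\leq K.
\]
Comparing degrees shows that the product has $O(n^2/K^2)$ factors. Absorb them successively into the power of $p_1$ by Proposition \ref{prop:absorb}. By Lemma \ref{lem:kappa}, each step replaces a factor $Z_j$ by $e^{-O(K)}(\theta p_1)^{|\sigma_j|}$. Therefore
\[
E(n)\leq E(\lceil n/2\rceil)+O(n^2/K)=E(\lceil n/2\rceil)+O(n^{5/3}),
\]
and so $E(n)=O(n^{5/3})=O(N^{5/6})$. The result follows from $s_{\rho_n}*s_{\rho_n}\geq Z_nZ_{n-1}$. \hfill$\square$

\medskip\noindent
For the upper bounds, and again in the next section, we use one character estimate. Write $\chi^\lambda$ for the character of $S^\lambda$, and $\chi=\chi^{\rho_n}$.

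\begin{lemma}[Larsen--Shalev, Theorem 1.3 of \cite{LaS}]\label{lem:LS}
There is a constant $C_0$ such that $|\chi^\alpha(w)|\leq C_0(f^\alpha)^{3/5}$ for all $k$, all partitions $\alpha$ of $k$, and all $w\in S_k$ without fixed points.
\end{lemma}

\noindent
Their theorem has exponent $1/2+o(1)$ as $k\to\infty$, and the constant covers the small values of $k$.

\medskip
\noindent\emph{Proof of the rest of Theorem \ref{thm:main}:}
We have $\sum_\lambda g_\lambda f^\lambda=(f^{\rho_n})^2=\kappa_n\sum_\lambda(f^\lambda)^2$. So some $\lambda$ has $g_\lambda\leq\kappa_nf^\lambda$, and part (3) follows from Lemma \ref{lem:kappa}.

Now suppose that $L=\lambda_1+\lambda_1'=o(N)$, and fix a small $\varepsilon>0$. Using hats for characters divided by their degrees, we have
\[
\frac{g_\lambda}{\kappa_nf^\lambda}=\sum_{w\in S_N}\widehat\chi(w)^2\,\widehat\chi^\lambda(w),\qquad\sum_{w\in S_N}\widehat\chi(w)^2=\frac1{\kappa_n}.
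\]
Suppose that $w$ moves exactly $k>\varepsilon N$ points. Restricting to the symmetric group on these points, Lemma \ref{lem:LS} bounds $|\widehat\chi^\lambda(w)|$ by $C_0\max(f^\alpha)^{-2/5}$, taken over $\alpha\subseteq\lambda$ of size $k$. Such an $\alpha$ has hook lengths at most $L$, so $f^\alpha\geq(k/(eL))^k$. Hence $|\widehat\chi^\lambda(w)|\leq\kappa_n$ for large $n$, and these $w$ contribute at most $1$ to the first sum.

Every other $w$ lies in one of $\binom Nk$ conjugates of $S_k$, where now $k=\lfloor\varepsilon N\rfloor$. For $\alpha\subseteq\rho_n$ of size $k$ we have $f^{\rho_n/\alpha}/f^{\rho_n}\leq1/f^\alpha\leq(2n)^k/k!$. There are at most $2^k$ such $\alpha$, and $4n^2\leq8N$. So these $w$ contribute at most
\[
\binom Nk\sum_{w\in S_k}\widehat\chi(w)^2=\binom Nk\,k!\sum_\alpha\left(\frac{f^{\rho_n/\alpha}}{f^{\rho_n}}\right)^2\leq\binom Nk\frac{(16N)^k}{k!}\leq\left(\frac{4eN}k\right)^{2k}.
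\]
This is $\exp(O(\varepsilon\log(1/\varepsilon))N)$. Since $\varepsilon$ was arbitrary, $g_\lambda\leq\theta^Ne^{o(N)}f^\lambda$. Part (2) gives the matching lower bound. \hfill$\square$

\section{Splitting the Square using Character Estimates}\label{sec:split}
\noindent
We begin by recalling how self-conjugate partitions behave on the alternating group. As usual, $z_\alpha$ is the order of the centraliser of a permutation of cycle type $\alpha$.

\begin{lemma}[See \cite{JK} Section 2.5]\label{lem:alt}
Let $\lambda=\lambda'$ have size at least $2$. Let $\tau$ be the partition formed by its diagonal hook lengths, and put $\epsilon=(-1)^{(|\lambda|-\ell(\tau))/2}$. There is an involution $\omega$ of $S^\lambda$ with $\omega w=\sgn(w)w\omega$ for all $w$. Its eigenspaces are non-isomorphic irreducible representations of the alternating group. The function $\delta_\lambda(w)=\tr(\omega w)$ vanishes unless $w$ has cycle type $\tau$, in which case $\delta_\lambda(w)^2=\epsilon z_\tau$ and $\chi^\lambda(w)=\epsilon$.
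\end{lemma}

\noindent
From now on $S=S^{\rho_n}$, and $\omega,\tau,\epsilon$ refer to $\rho_n$. Thus $\tau=(2n-1,2n-5,\ldots)$, and $\epsilon=-1$ exactly when $n\equiv2\pmod4$. The exchange $\phi$ of the two factors and the operator $\Omega=\omega\otimes\omega$ are commuting involutions of the $S_N$-module $S\otimes S$. They therefore act on the space $V_\lambda=(S\otimes S\otimes S^\lambda)^{S_N}$, which has dimension $g_\lambda$.

\begin{definition}
A partition $\lambda$ of $N$ is \emph{full} if all four joint eigenvalues $(\pm1,\pm1)$ of $(\phi,\Omega)$ occur on $V_\lambda$. Its \emph{depth} is $N-\max(\lambda_1,\lambda_1')$.
\end{definition}

\noindent
The map $\omega\otimes1$ induces an isomorphism $V_\lambda\to V_{\lambda'}$ which carries the joint eigenvalue $(u,v)$ to $(uv,v)$. In particular $\lambda$ is full if and only if $\lambda'$ is. Averaging over $S_N$ gives the traces on $V_\lambda$:
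\begin{equation}\label{eq:traces}
\tr\phi=t(\lambda),\qquad\tr\phi\Omega=t(\lambda'),\qquad\tr\Omega=\epsilon\chi^\lambda(\tau),\qquad\text{where}\quad t(\lambda)=\frac1{N!}\sum_w\chi(w^2)\chi^\lambda(w).
\end{equation}

\begin{proposition}\label{prop:deep}
For large $n$, every partition of depth at least $N/3$ is full.
\end{proposition}

\begin{proof}
Let $\alpha$ be a cycle type with $a_j$ parts equal to $j$, and let $\alpha^2$ be the cycle type of the square. It has $a_j+2a_{2j}$ parts equal to $j$ if $j$ is odd, and $2a_{2j}$ if $j$ is even. We use the inequalities $(2r)!\leq4^r(r!)^2$ and, for odd $j$, $(a_j+2a_{2j})!\leq(N/j)^{a_j}(2a_{2j})!$. Together with column orthogonality they give
\[
\frac{|\chi(\alpha^2)|}{z_\alpha}\leq\frac{\sqrt{z_{\alpha^2}}}{z_\alpha}\leq\prod_{j\text{ odd}}\frac{(\sqrt N/j)^{a_j}}{a_j!}\leq\frac{N^{a_1/2}}{a_1!}\,e^{\sqrt N\log N}.
\]
Next restrict $\chi^\lambda$ to $S_{N-a_1}$. Lemma \ref{lem:LS} and H\"older's inequality give
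\[
|\chi^\lambda(\alpha)|\leq C_0\sum_{|\mu|=N-a_1}f^{\lambda/\mu}(f^\mu)^{3/5}\leq C_0(f^\lambda)^{3/5}\Bigl(\sum_{|\mu|=N-a_1}f^{\lambda/\mu}\Bigr)^{2/5}\leq C_0(f^\lambda)^{3/5}(2N)^{a_1/5},
\]
since a partition of size at most $N$ has at most $\sqrt{2N}$ removable boxes. There are $e^{O(\sqrt N)}$ cycle types, and $(2N^{7/10})^{a_1}/a_1!\leq\exp(2N^{7/10})$. Hence $|t(\lambda)|\leq e^{o(N)}(f^\lambda)^{3/5}$ uniformly in $\lambda$. Also $|\chi^\lambda(\tau)|\leq\sqrt{z_\tau}=e^{o(N)}$. So all three traces in \eqref{eq:traces} have absolute value at most $e^{o(N)}(f^\lambda)^{3/5}$.

A box $(i,j)$ of $\lambda$ with $i,j\geq2$ satisfies $i+j-1\leq ij/2+1\leq N/2+1$. So if $\lambda$ has depth at least $N/3$ and $N\geq6$, then $\lambda$ meets at most $2N/3$ antidiagonals. We obtain standard tableaux by filling the antidiagonals in turn, each in an arbitrary order. Since $r!\geq2^{r-1}$, this shows that $f^\lambda\geq2^{N/3}$. Theorem \ref{thm:main} part (2) now gives
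\[
g_\lambda\geq(2^{2/15}\theta)^Ne^{-o(N)}(f^\lambda)^{3/5}.
\]
As $2^{2/15}\theta>1.01$, the three traces are $o(g_\lambda)$. Each joint eigenspace therefore has dimension $(1/4+o(1))g_\lambda$.
\end{proof}

\noindent
To reach smaller depths, we make the monotonicity of Kronecker coefficients \cite{CHM} \cite{Man} compatible with $\phi$ and $\Omega$.

\begin{proposition}\label{prop:mono}
Let $n\geq4$. If a partition $\gamma$ of $N_{n-2}$ is full, then so is the partition $\lambda=\gamma+(2n-1)$ of $N$.
\end{proposition}

\begin{proof}
Suppose we are given embeddings $\iota_i:S^{\alpha_i}\boxtimes E_i\to S^{\beta_i}$ of $S_m\times S_r$-modules for $i=1,2,3$, and a nonzero $S_r$-invariant $\xi\in E_1\otimes E_2\otimes E_3$. The formula
\begin{equation}\label{eq:avg}
x\longmapsto\sum_{w\in S_{m+r}}w\,(\iota_1\otimes\iota_2\otimes\iota_3)(x\otimes\xi)
\end{equation}
maps invariants of $S^{\alpha_1}\otimes S^{\alpha_2}\otimes S^{\alpha_3}$ to invariants of $S^{\beta_1}\otimes S^{\beta_2}\otimes S^{\beta_3}$.

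Realise each $S^\alpha$ as the space of highest weight vectors of weight $\alpha$ in $W^{\otimes|\alpha|}$, where $\dim W$ is large. Concatenation embeds $S^\alpha\boxtimes S^\eta$ in $S^{\alpha+\eta}$. For these embeddings \eqref{eq:avg} is, up to a nonzero scalar, multiplication by $\xi$ in the domain $\Sym(W\otimes W\otimes W)$, so it is injective. Since $\rho_r=\rho_{r-1}+(1^r)$, we get an injection $V_\mu\to V_{\mu+(r)}$ of the form \eqref{eq:avg} for each partition $\mu$ of $N_{r-1}$, with $(E_1,E_2,E_3)=(\sgn,\sgn,\mathbf1)$. Twisting the first two factors by the sign gives another one, with $(\mathbf1,\mathbf1,\mathbf1)$. Let $\Psi:V_\gamma\to V_\lambda$ be the second injection for $r=n-1$, followed by the first for $r=n$.

By Pieri's rule, $s_{\rho_n}$ has coefficient $1$ in $s_{\rho_{n-2}}h_{n-1}e_n$, and $h_{n-1}e_n=s_{(n,1^{n-1})}+s_{(n-1,1^n)}$. The second hook does not fit inside $\rho_n$. So for $E=S^{(n,1^{n-1})}$ there is an embedding $\iota:S^{\rho_{n-2}}\boxtimes E\to S$, unique up to a scalar. There is also an embedding $S^\gamma\boxtimes\mathbf1\to S^\lambda$, and $S^\gamma$ occurs only once in the restriction of $S^\lambda$. Let $\Phi:V_\gamma\to V_\lambda$ be the map \eqref{eq:avg} built from $\iota$, $\iota$, this last embedding, and a vector $\xi$ spanning the invariants of $E\otimes E$.

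By the same multiplicity one statement, the composite embedding $S^{\rho_{n-2}}\to S$ used in $\Psi$ is $\iota(-\otimes v)$, for a vector $v\in E$ on which $S_{n-1}\times S_n$ acts by $\mathbf1\boxtimes\sgn$. The average of $v\otimes v$ over $S_{2n-1}$ is a multiple of $\xi$. So $\Psi$ is a multiple of $\Phi$, and $\Phi$ is injective.

The tensor $\xi$ is symmetric, so $\Phi$ commutes with $\phi$. Let $\omega_0$ and $\omega_E$ be the involutions of $S^{\rho_{n-2}}$ and $E$ from Lemma \ref{lem:alt}. Uniqueness gives $\omega\iota=\pm\iota(\omega_0\otimes\omega_E)$ and $(\omega_E\otimes\omega_E)\xi=\pm\xi$. Hence $\Omega\Phi=\pm\Phi\Omega$, and $\Phi$ sends the four joint eigenspaces into four different joint eigenspaces.
\end{proof}

\noindent
Bounded depth is handled by counting leading terms, as was done for $g_\lambda$ itself in \cite{Val}.

\begin{proposition}\label{prop:shallow}
Fix a partition $\nu$ of $k\geq1$, and let $\lambda=(N-k,\nu)$. For large $n$ the joint eigenvalues $(1,\pm1)$ both occur on $V_\lambda$, and $\lambda$ is full unless $\nu$ is $(1)$ or $(2)$. The operator $\phi$ is the identity on $V_{(N)}$, $V_{(N-1,1)}$ and $V_{(N-2,2)}$.
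\end{proposition}

\begin{proof}
Consider the $S_k$-module
\[
X_k=(S\otimes S)^{S_{N-k}}=\bigoplus_{|\beta|=N-k}B_\beta\otimes B_\beta,\qquad B_\beta=\Hom_{S_{N-k}}(S^\beta,S).
\]
It has dimension $O(n^k)$. The operator $\phi$ exchanges the two factors of each summand, and $\Omega$ sends the summand of $\beta$ to that of $\beta'$. By Frobenius reciprocity and Pieri's rule, $\Hom_{S_k}(S^\nu,X_k)$ is the direct sum of $V_\lambda$ and boundedly many $V_\mu$ with $\mu_1>N-k$, compatibly with $\phi$ and $\Omega$. Each such $V_\mu$ has dimension at most $\dim X_{k-1}=O(n^{k-1})$.

There are $\binom nk$ ways to obtain $\beta$ by deleting $k$ corners of $\rho_n$, and only $o(n^k)$ of these $\beta$ are self-conjugate. In each case $B_\beta=\C S_k$. So for either sign $v$, the $(1,v)$-eigenspace of $X_k$ contains on the order of $n^k$ copies of $\Sym^2\C S_k$, and the $(-1,v)$-eigenspace contains as many copies of $\bigwedge^2\C S_k$. The symmetric square always contains $\C S_k$. The exterior square is the sign representation for $k=2$. For $k\geq3$ it contains $\C S_k$, spanned by the vectors $w\wedge wc$ for a fixed $3$-cycle $c$. This proves the first assertion.

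By Pieri's rule, $S$ is multiplicity free on $S_{N-2}\times S_2$, so the invariants of this subgroup in $S\otimes S$ are symmetric. Each of the last three representations has a nonzero vector fixed by $S_{N-2}\times S_2$, so none of them occurs in $\bigwedge^2S$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:split}:}
We first show that there is a constant $k_0$ such that every $\lambda$ of depth $k\geq k_0$ is full. We may assume that $\lambda_1=N-k$. By Proposition \ref{prop:deep} we may also assume that $3k<N$. Let $m\equiv n\pmod2$ be maximal with $N_m\leq3k$. If $k_0$ is large enough, then $N_m\geq2k+1$ and Proposition \ref{prop:deep} applies to $\rho_m$. The partition $(N_m-k,\lambda_2,\lambda_3,\ldots)$ has depth $k\geq N_m/3$, so it is full. Repeated use of Proposition \ref{prop:mono} shows that $\lambda$ is full.

Combining this with Proposition \ref{prop:shallow}, we find that for large $n$ every partition is full except $(N)$, $(N-1,1)$, $(N-2,2)$ and their conjugates. For $(N-1,1)$ and $(N-2,2)$ the joint eigenvalues are $(1,1)$ and $(1,-1)$, so for their conjugates they are $(1,1)$ and $(-1,-1)$. The line $V_{(N)}$ has joint eigenvalue $(1,\epsilon)$ by \eqref{eq:traces}, so $V_{(1^N)}$ has $(\epsilon,\epsilon)$. Reading off the eigenvalues of $\phi$ gives parts (1) and (2).

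The $+1$-eigenspace of $\Omega$ on $S\otimes S$ is induced from $U^+\otimes U^+$, and also from $U^-\otimes U^-$. The $-1$-eigenspace is induced from $U^+\otimes U^-$. By Frobenius reciprocity, reading off the eigenvalues of $\Omega$ gives part (3) for the restrictions of all $S^\lambda$ with $\lambda\neq\lambda'$.

Finally let $\lambda=\lambda'$. Then $\lambda$ is full, so in each of the three products the multiplicities of the two halves of $S^\lambda$ add up to at least $2$. With $\delta=\delta_{\rho_n}$, the character of $U^u\otimes U^v$ is
\[
\tfrac14\bigl(\chi^2+uv\,\delta^2+(u+v)\epsilon\,\delta\bigr).
\]
The difference of the two multiplicities is the inner product of this with $\delta_\lambda$ over $A_N$. The functions $\chi^2$ and $\delta^2$ are invariant under conjugation by $S_N$, so they are orthogonal to $\delta_\lambda$. Also $\langle\delta,\delta_\lambda\rangle$ is $0$ or $2$. The multiplicities thus differ by at most $1$, and both are positive. \hfill$\square$

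\section{Extension using Modular Representation Theory}
\noindent
The argument of Section \ref{sec:spin} carries over to positive characteristic whenever the spin characters in it are projective. Here a \emph{projective character} is the ordinary character of the lift of a projective module. The facts we need are collected below.

\begin{lemma}[See \cite{Ser} Chapters 14--16 and 18]\label{lem:proj}
Let $G$ be a finite group and $p$ a prime.
\begin{enumerate}
\item The characters $\Pi_D$ of the projective covers of the simple $\overline{\mathbb F}_pG$-modules $D$ are linearly independent, and the regular character is $\sum_D(\dim D)\Pi_D$.
\item An irreducible character whose degree is divisible by the $p$-part of $|G|$ is projective, and its reduction modulo $p$ is simple and projective.
\item Projective characters remain projective after induction, and after multiplication by any character.
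\end{enumerate}
\end{lemma}

\noindent\emph{Proof of Theorem \ref{thm:modular}:}
Write $F\geq_pG$ if $F-G$ is a nonnegative real combination of projective characters. By Lemma \ref{lem:proj} part (3), such inequalities between nonnegative elements can be multiplied.

Let $\mu$ be a strict partition of $k$ with $\mu_1\leq n$. Every factor in the formula for $d(P_\mu)$ is prime to $p$, because $\mu_i+\mu_j<2n\leq p$. By Lemma \ref{lem:P} part (3) and Lemma \ref{lem:proj} part (2), the spin character $\zeta^\mu$ is projective. So $\zeta^\mu\zeta^\nu$ is a projective character of $\widetilde S_k$ for every strict partition $\nu$ of $k$. It factors through $S_k$, and is projective there because $p$ is odd. Hence $P_\mu\circ P_\nu\geq_p0$.

All the partitions that arise in the proofs of Theorem \ref{thm:rec} and Corollary \ref{cor:Z} are contained in $\rho_n$. Those proofs therefore hold with $\geq_p$ in place of $\geq$, and give
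\[
s_{\rho_n}*s_{\rho_n}\geq_p2^{1-N}p_1^N.
\]
The hook lengths of $\rho_n$ are less than $p$, so $S^{\rho_n}$ and its square have projective reductions. Comparing the coefficients of $\Pi_D$ finishes the proof. \hfill$\square$

\medskip

\noindent\textbf{Remark:} Three questions remain open. The product $\circ$ involves division by $2$, and our method does not reach the $2$-modular conjecture of \cite{BBS}. We have not made the threshold in Theorem \ref{thm:split} explicit, so that theorem says nothing about small $n$. Finally, Theorem \ref{thm:main} determines $\min_\lambda g_\lambda/f^\lambda$ only up to a factor $e^{O(N^{5/6})}$. We expect this minimum to be within a constant factor of $(f^{\rho_n})^2/N!$, but we have not proved it.

\end{document}
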